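\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathrm E}
\newcommand{\A}{\mathsf A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\dom}{\mathsf D}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The parabolic Kato problem beyond $A_2$]{The parabolic Kato square root problem\\ beyond $A_2$-weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
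We prove the Kato square root estimate for degenerate parabolic operators with complex coefficients, measurable in space and time, whenever the weight is doubling and supports an $L^2$-Poincar\'e inequality. The argument needs no coordinates and works on metric measure spaces with these two properties. We also show that the Poincar\'e inequality cannot be dropped. In every dimension $n\ge3$ the estimate fails for a weight that belongs to $A_p$ for all $p>2$, with coefficients that are scalar, independent of time and arbitrarily close to the weight.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $w$ be a weight on $\R^n$. We study the operator
\[
\cH u=\partial_tu-w^{-1}\operatorname{div}_x(A\nabla_xu)
\]
in $L^2(\R^{n+1},d\mu)$, where $d\mu=w(x)\,dx\,dt$ and $w^{-1}A(x,t)$ is a measurable, bounded and uniformly accretive complex matrix. The energy space $\E$ consists of the functions with $u,\nabla_xu,D_t^{1/2}u\in L^2(\mu)$; see Section~\ref{s:op}. Ataei, Egert and Nystr\"om \cite{AtEN} proved that $\dom(\sqrt\cH)=\E$ when $w\in A_2$. Our aim is to find out how much of this assumption is needed.

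A weight is \emph{$2$-admissible} if $dw=w\,dx$ is doubling and, for smooth $u$ and all balls $B$ of radius $r$,
\[
\fint_B\Big|u-\fint_Bu\,dw\Big|\,dw\le Cr\Big(\fint_B|\nabla u|^2\,dw\Big)^{1/2}.
\]
This is the usual hypothesis in the regularity theory of degenerate equations \cite{HKM}. It holds for $A_2$-weights, but it does not even force $w^{-1}$ to be locally integrable. For instance, if $n\ge2$, then $|x|^\gamma$ is $2$-admissible for every $\gamma>-n$, and it is in $A_2$ only for $|\gamma|<n$.

\begin{thm}\label{main}
Let $w$ be $2$-admissible. Then $\cH$ is maximal accretive in $L^2(\mu)$, $\dom(\sqrt\cH)=\E$, and
\[
\|\sqrt\cH\,u\|_{L^2(\mu)}\sim\|\nabla_xu\|_{L^2(\mu)}+\|D_t^{1/2}u\|_{L^2(\mu)}\qquad(u\in\E).
\]
The constants depend only on the doubling, Poincar\'e and ellipticity constants. The same holds on every metric measure space with a gradient as in Section~\ref{s:space}.
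\end{thm}

The last sentence covers, for example, every complete Riemannian manifold with volume doubling and the scale-invariant $L^2$-Poincar\'e inequality. The elliptic Kato estimate follows in the same generality, see \eqref{auto}.

It is natural to hope that the estimate holds for all weights, or at least for all Muckenhoupt weights. This is false.

\begin{thm}\label{counter}
Let $n\ge3$ and $0<\kappa\le1/2$. There are a locally Lipschitz weight $w\in\bigcap_{p>2}A_p(\R^n)$ and a measurable $a:\R^n\to\C$ with $|a-1|\le\kappa$ such that, for $A=awI$, the operator $\cH$ is maximal accretive but $\E\not\subset\dom(\sqrt\cH)$.
\end{thm}

Thus, for $n\ge3$, the Kato estimate holds for all $w\in A_p$ and all $A$ if and only if $p\le2$. We do not decide whether it can fail for some weight when $n\le 2$.

The elliptic Kato problem was solved in \cite{AHLMT}, and for $A_2$-weights in \cite{CUR,ARR}. The unweighted parabolic problem was solved in \cite{N} for time-independent coefficients and in \cite{AEN} in general. Recent work treats $L^p$-bounds \cite{BEK,Baadi}, with weights still in $A_2$, and kinetic operators \cite{Nkin}. Outside $\R^n$ there are elliptic results on Lie groups \cite{BtEM}, on manifolds with bounds on the Ricci curvature and the injectivity radius \cite{BM,AMR}, on locally cylindrical manifolds \cite{BR2}, and for matrix weights that reduce to such geometries \cite{BR1,BR2}. Some of these concern first-order systems or local hypotheses, which we do not address. On doubling metric spaces, Bandara \cite{Ban} obtains quadratic estimates under additional hypotheses on the operator. To our knowledge, both theorems above are new already in their elliptic versions.

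In \cite{AHLMT,AtEN} one approximates $\nabla f$ by its averages, which amounts to comparing $f$ with affine functions. In our setting nothing plays the role of the affine functions, and we have to manufacture a substitute. There are three ingredients.
\begin{itemize}
\item We reduce the quadratic estimate to a bound for the local distance from $f$ to solutions of the equation. This bound is in the spirit of Dorronsoro's theorem \cite{Dor}; for the unperturbed Laplacian on metric spaces, compare Hyde \cite{Hyde}. No off-diagonal estimates are needed.
\item We replace coordinates by \emph{frames}: finite families of functions that remain independent and almost harmonic along a tree of cubes. A corona decomposition, in the sense of \cite{DS}, shows that the error in approximating $f$ by a frame produces longer frames.
\item The length of a frame is bounded, for the same reason as the dimension in \cite{Che,CM}. We can therefore run the $Tb$-argument of \cite{AHLMT}, with resolvent test functions as in \cite{AtEN}, inside a downward induction on the length.
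\end{itemize}

Theorem~\ref{counter} starts from the matrices behind McIntosh's abstract counterexample \cite{Mc}. We transfer them to Gaussian space, a device related to \cite{MvN}, then to a finite graph, and finally to a system of rooms in $\R^n$. That diffusions in three dimensions can approximate nonlocal forms is known from \cite{CES}. The point here is to achieve this with uniform $A_p$-bounds.

Sections~\ref{s:pre}--\ref{s:proof} prove Theorem~\ref{main}, and Section~\ref{s:counter} proves Theorem~\ref{counter}.

\section{Preliminaries and basic assumptions}\label{s:pre}

\subsection{The space and the gradient}\label{s:space}
Let $(X,d)$ be a complete metric space with a doubling Borel measure $w$, finite and positive on balls. Let $\mathcal K$ be a separable Hilbert space and let $\nabla:V\subset L^2(w)\to L^2(w;\mathcal K)$ be a closed operator. We assume the following.
\begin{itemize}
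\item[(G)] Every Lipschitz function $\phi$ with bounded support lies in $V$, with $|\nabla\phi|\le\operatorname{Lip}\phi$. For $u\in V$ we have $\phi u\in V$ and $\nabla(\phi u)=\phi\nabla u+u\nabla\phi$. Moreover, $\nabla u=0$ a.e.\ on any open set on which $u$ is constant.
\item[(P)] There are $q\in(1,2)$, $\sigma\ge1$ and $C$ such that, for $u\in V$ and all balls $B$ of radius $r$,
\[
\Big(\fint_B|u-u_B|^{q'}dw\Big)^{1/q'}\le Cr\Big(\fint_{\sigma B}|\nabla u|^qdw\Big)^{1/q}.
\]
\end{itemize}
Here $u_B$ is the mean and $q'$ the conjugate exponent. We put $L=\nabla^*\nabla$.

For a weight on $\R^n$, $\nabla$ denotes the closure of the gradient on $C_0^\infty(\R^n)$. If $w$ is $2$-admissible, this closure exists \cite[Ch.~20]{HKM}, and (G) follows by mollification. By the theorem of Keith and Zhong \cite{KZ}, the Poincar\'e inequality remains true with some exponent $q<2$ on the right. Taking $q$ close to $2$, the Sobolev--Poincar\'e inequality \cite[Thm.~5.1]{HK} gives (P). All constants are quantitative, and the same results apply on the manifolds mentioned above. For $w\in A_2$, $V$ is the Sobolev space used in \cite{AtEN}.

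\subsection{The coefficients and floating constants}
The coefficients are a measurable family $\A(x,t)$ of operators on $\mathcal K$ with $\|\A\|\le c_2$ and $\Re\langle\A\xi,\xi\rangle\ge c_1|\xi|^2$, where $c_1>0$. On $\R^n$ we take $\A=w^{-1}A$. A constant is \emph{structural} if it depends only on $c_1,c_2$, the doubling constant and the constants in (P). Constants implicit in $\lesssim$ and $\sim$ are structural.

\subsection{Cubes and trees}
Give $Z=X\times\R$ the metric $\max\{d(x,y),|t-s|^{1/2}\}$ and the doubling measure $d\mu=dw\,dt$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and
\[
[g]_U=\Big(\fint_U|g|^2\Big)^{1/2},
\]
where the average is taken with respect to $\mu$, or to $w$ if $U\subset X$.

Christ's theorem \cite{Chr} provides nested partitions $\cD_k$, $k\in\mathbb Z$, of $Z$ into open \emph{cubes}, up to null sets. A cube $Q\in\cD_k$ has size $\la_k=\la_0\delta^k$ and satisfies $B(z_Q,a_0\la_k)\subset Q\subset B(z_Q,\la_k)$ and
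\begin{equation}\label{thin}
\mu\{z\in Q:\dist(z,Z\setminus Q)\le s\la_k\}\lesssim s^\eta\mu(Q)\qquad(0<s<1),
\end{equation}
with structural $\delta,a_0,\eta\in(0,1)$. For $c\ge1$, $cQ$ denotes the ball $B(z_Q,c\la_k)$. By discarding generations we arrange that $\delta\le a_0/(20\sigma)$. Then $8\sigma P\subset2Q$ for all cubes $P\subsetneq Q$, and every $Q$ has a child $P$ with $4\sigma P\subset Q$.

A \emph{tree} with top $R$ is a finite family $S\ni R$ of subcubes of $R$ such that $Q\in S$ and $Q\subset P\subset R$ imply $P\in S$.

\section{The parabolic operator}\label{s:op}

Let $\E=L^2(\R;V)\cap H^{1/2}(\R;L^2(w))$ and $\D u=(\nabla u,D_t^{1/2}u)$. Here $D_t^{1/2}$ and the Hilbert transform $H_t$ have the symbols $|\tau|^{1/2}$ and $i\operatorname{sgn}\tau$. We define $\cH$ as the operator in $L^2(\mu)$ associated with the form
\[
\fa(u,v)=\langle\A\nabla u,\nabla v\rangle+\langle H_tD_t^{1/2}u,D_t^{1/2}v\rangle\qquad(u,v\in\E).
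\]

\subsection{Hidden coercivity and resolvents}
For a small structural $\delta_0$, Kaplan's estimate \cite{Kap} reads
\begin{equation}\label{kaplan}
\Re\fa(u,(1+\delta_0H_t)u)\gtrsim\|\D u\|^2.
\end{equation}
Together with the Lax--Milgram lemma, it shows that $\cH$ is maximal accretive and injective, that $\dom(\cH)$ is dense in $\E$, and that $\cH^*$ is associated with the adjoint form. See \cite[Lem.~4.1, Prop.~4.2]{AtEN}, where the proofs use only that $\nabla$ is closed, densely defined and acts in $x$. With $\cE_\la=(1+\la^2\cH)^{-1}$ we have
\begin{align}
\|\cE_\la^*g\|+\la\|\nabla\cE_\la^*g\|+\la^2\|\cH^*\cE_\la^*g\|&\lesssim\|g\|,\label{res1}\\
\la^{-1}\|u-\cE_\la u\|+\|\D\cE_\la u\|&\lesssim\|\D u\|\qquad(u\in\E).\label{res2}
\end{align}
The first line follows from accretivity. For the second, $v=u-\cE_\la u$ satisfies $\la^{-2}\langle v,\cdot\rangle+\fa(v,\cdot)=\fa(u,\cdot)$, and we test with $(1+\delta_0H_t)v$.

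\subsection{Local estimates}
A \emph{cutoff at scale $r$} is a function $\phi:Z\to[0,1]$ with bounded support that is $C/r$-Lipschitz in $x$ and $C/r^2$-Lipschitz in $t$. Multiplication by $\phi$ is bounded on $\E$, by (G) and interpolation in $t$. By mollification in $t$,
\begin{equation}\label{comm}
\fa(\phi u,v)=\fa(u,\phi v)+\int\big(u\,\partial_t\phi-\langle\A\nabla u,\nabla\phi\rangle\big)\bar v+u\langle\A\nabla\phi,\nabla v\rangle\,d\mu .
\end{equation}
For $u\in\E$, an open set $U$ and $g\in L^2(U)$, we say that $\cH u=g$ in $U$ if $\fa(u,v)=\langle g,v\rangle$ for all $v\in\E$ with compact support in $U$. Suppose this holds and $\phi$ is supported in $U$. Test with $\phi^2u$. The time derivative contributes $-\int|u|^2\phi\,\partial_t\phi\,d\mu$ to the real part, and we obtain Caccioppoli's inequality
\begin{equation}\label{cacc}
\|\phi\nabla u\|\lesssim r^{-1}\|u\|_{L^2(U)}+r\|\cH u\|_{L^2(U)}.
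\end{equation}
Its analogue for $L$ holds on $X$. In both, a constant may be subtracted from $u$.

If $B=B'\times I$ is a ball of radius $r$ in $Z$ and $m_u(t)$ is the mean of $u(\cdot,t)$ over $B'$, then
\begin{equation}\label{poinc}
[u-m_u]_B\lesssim r[\nabla u]_{\sigma B},\qquad[m_u-u_B]_B\lesssim r^2[\partial_tu]_B.
\end{equation}

\subsection{Time-independent coefficients}
For maximal accretive $T$,
\begin{equation}\label{bala}
T^{1/2}f=\frac1\pi\int_0^\infty s^{-1/2}(s+T)^{-1}Tf\,ds\qquad(f\in\dom(T)).
\end{equation}
If $\A$ is independent of $t$, the Fourier transform in $t$ turns $\cH$ into $i\tau+L_\A$, where $L_\A=\nabla^*\A\nabla$. Let $f\in\dom(L_\A)$ and $u_r(x,t)=f(x)r^{1/2}\varphi(rt)$, with $\hat\varphi\in C_0^\infty$ and $\|\varphi\|_2=1$. By \eqref{bala} and dominated convergence,
\begin{equation}\label{auto}
\|\sqrt\cH u_r\|\to\|\sqrt{L_\A}f\|_{L^2(w)},\qquad\|\D u_r\|\to\|\nabla f\|_{L^2(w)}\qquad(r\to0).
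\end{equation}

\section{Littlewood--Paley theory on trees}

The self-adjoint operator $\Lambda=L+|D_t|$ has form domain $\E$. For $f\in\E$ let $f_k=1_{[0,\la_k^{-2}]}(\Lambda)f$, $\Delta_kf=f_{k+1}-f_k$, and
\[
b_kf=\la_k^{-1}\big(|f-f_k|+|\Delta_kf|\big)+|\nabla\Delta_kf|+\la_k\big(|Lf_k|+|\partial_tf_k|\big)+\la_k^2|\nabla\partial_tf_k|.
\]
For $Q\in\cD_k$ we define two seminorms on $\E$:
\[
\beta_Q(f)=[b_kf]_{4Q},\qquad o_Q(f)=\la_k^{-1}\inf_{c\in\C}[f-c]_{4Q}.
\]
The spectral theorem gives $\sum_k\|b_kf\|^2\lesssim\|\D f\|^2$. By bounded overlap and \eqref{poinc} applied to $f_k$,
\begin{equation}\label{LP}
\sum_Q\beta_Q(f)^2\mu(Q)+\sup_k\sum_{Q\in\cD_k}o_Q(f)^2\mu(Q)\lesssim\|\D f\|^2.
\end{equation}
By doubling, $o_P\le C_0o_Q$ if $P$ is a child of $Q$.

\begin{lem}\label{meyers}
There is a structural $p>2$ with the following property. If $f\in\E$ and $Q\in\cD_k$, then $|\nabla f_k|\le F+F'$ on $2Q$, where
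\[
\Big(\fint_{2Q}F^p\,d\mu\Big)^{1/p}\lesssim o_Q(f)+\beta_Q(f),\qquad[F']_{2Q}\lesssim\beta_Q(f).
\]
In particular, for measurable $U\subset2Q$,
\begin{equation}\label{UI}
\Big(\frac1{\mu(Q)}\int_U|\nabla f_k|^2d\mu\Big)^{1/2}\lesssim\Big(\frac{\mu(U)}{\mu(Q)}\Big)^{\frac12-\frac1p}o_Q(f)+\beta_Q(f).
\end{equation}
\end{lem}

\begin{proof}
Abbreviate $\la=\la_k$, $o=o_Q(f)$ and $\beta=\beta_Q(f)$. Write $4Q=4B\times I$ and let $u=\fint_If_k\,dt$. Then
\[
[\nabla(f_k-u)]_{4Q}\lesssim\beta,\qquad\la[Lu]_{4B}\le\beta,\qquad\inf_c[u-c]_{4B}\le\la(o+\beta).
\]
The function $e=(\la^{-2}+L)^{-1}(1_{4B}Lu)$ satisfies $\int_X(\la^{-2}|e|^2+|\nabla e|^2)\,dw\lesssim\beta^2w(B)$. By (P), $(\fint_{4B}|e/\la|^{q'})^{1/q'}\lesssim\beta$.

Now $h=u-e$ solves $Lh=\la^{-2}e$ in $4B$. Caccioppoli's inequality gives $[\nabla h]_{3B}\lesssim o+\beta$. Combined with (P), it also gives
\[
[\nabla h]_{B'}\lesssim\Big(\fint_{2\sigma B'}|\nabla h|^q\Big)^{1/q}+[e/\la]_{2\sigma B'}
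\]
for all balls $B'$ of radius at most $\la$ with $2\sigma B'\subset4B$. By Gehring's lemma on doubling spaces \cite[Thm.~3.3]{ZG}, this family of inequalities implies, for a structural $p\in(2,q']$,
\[
\Big(\fint_{2B}|\nabla h|^p\Big)^{1/p}\lesssim[\nabla h]_{3B}+\Big(\fint_{3B}|e/\la|^p\Big)^{1/p}\lesssim o+\beta.
\]
Take $F=|\nabla h|$ and $F'=|\nabla e|+|\nabla(f_k-u)|$.
\end{proof}

The next lemma controls maximal functions by square functions. It is essential that only cubes of the tree appear on the right.

\begin{lem}\label{stop}
Let $S$ be a tree with top $R\in\cD_m$, let $f\in\E$, and put $\Sigma=\sum_{Q\in S}\beta_Q(f)^2\mu(Q)$. For every $N>0$,
\begin{align}
\mu\Big(\bigcup_k\bigcup\{Q\in S\cap\cD_k:[\nabla(f_k-f_m)]_Q>N\}\Big)&\lesssim N^{-2}\Sigma,\label{weak1}\\
\mu\Big(\bigcup\{Q\in S:o_Q(f)>N\}\Big)&\lesssim N^{-p}o_R(f)^p\mu(R)+N^{-2}\Sigma.\label{weak2}
\end{align}
\end{lem}

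\begin{proof}
For $k\ge m$ let $S_k=S\cap\cD_k$, $U_k=\bigcup_{Q\in S_k}4Q$ and $e_k^2=\sum_{Q\in S_k}\beta_Q(f)^2\mu(Q)$. Choose a cutoff $\chi_k$ at scale $\la_k$ that is supported in $U_k$ and equals $1$ on $\bigcup_{Q\in S_k}2Q$. Put
\[
v_k=\sum_{m\le i<k}\chi_i\Delta_if.
\]
Since $\chi_i=1$ on $U_k$ for $m\le i<k$, we have $v_k=f_k-f_m$ on $U_k$. Also $\la_k^{-1}\|\chi_k\Delta_kf\|+\|\nabla(\chi_k\Delta_kf)\|\lesssim e_k$. Hence
\begin{align*}
\|\nabla v_{k+1}\|^2-\|\nabla v_k\|^2&=2\Re\langle Lf_k-Lf_m,\chi_k\Delta_kf\rangle+\|\nabla(\chi_k\Delta_kf)\|^2\\
&\le C\big(e_k^2+\delta^{k-m}e_me_k\big).
\end{align*}
The sequence $v_k$ is eventually constant, and its final value $v$ satisfies $\|\nabla v\|^2\lesssim\Sigma$. Therefore
\[
G=|\nabla v|+\Big(\sum_{k\ge m}1_{U_k}(b_kf)^2\Big)^{1/2}\quad\text{satisfies}\quad\|G\|^2\lesssim\Sigma.
\]

Let $Q\in S_k$ with $k>m$, and put $g=f_k-f_m$. On $4Q$ we have $g-v=-\sum_{i\ge k}\chi_i\Delta_if$, so that
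\[
|g-v|+|f-f_k|+\la_k^2|Lg|+\la_k^2|\partial_tf_k|\lesssim\la_kG.
\]
By \eqref{poinc} for $v$, $[g-m_g]_{4Q}\lesssim\la_k[G]_{4\sigma Q}$. Caccioppoli's inequality for $L$ at fixed $t$ now gives $[\nabla g]_Q\lesssim[G]_{4\sigma Q}$. The weak type $(1,1)$ of the maximal operator, applied to $G^2$, yields \eqref{weak1}.

Next, apply the first part of \eqref{poinc} to $f_m$ and the second to $f_k=g+f_m$. We obtain
\[
o_Q(f)\lesssim[G]_{4\sigma Q}+[\nabla f_m]_{4\sigma Q}\le[G]_{4\sigma Q}+[F']_{4\sigma Q}+[F]_{4\sigma Q},
\]
where $F,F'$ come from Lemma~\ref{meyers} for $R$ and are extended by zero outside $2R\supset4\sigma Q$. Use the weak type $(1,1)$ for $G^2$ and $F'^2$, and the $L^{p/2}$-bound for $F^2$. This gives \eqref{weak2} when $o_R(f),\beta_R(f)\le N$. Otherwise \eqref{weak2} is trivial.
\end{proof}

\section{Reduction to a quadratic estimate}

For $Q\in\cD_k$ and $f\in\E$ define
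\[
\alpha_Q(f)=\inf_h\big(\la_k^{-1}[f-h]_{4Q}+\la_k[\cH h]_{4Q}\big),
\]
where $h$ ranges over the functions in $\E$ for which $\cH h$ is an $L^2$-function in $4Q$. This is a seminorm. Taking $h$ constant on $4Q$ shows that $\alpha_Q\le o_Q$.

\begin{lem}\label{glue}
If $f\in\E$ and $\la_{k+1}\le\la\le\la_k$, then
\[
\|\la\cH\cE_\la f\|^2\lesssim\sum_{Q\in\cD_k}\alpha_Q(f)^2\mu(Q).
\]
\end{lem}

\begin{proof}
For $Q\in\cD_k$ choose a competitor $h_Q$, with value $\alpha_Q'$, such that $\Sigma=\sum_Q\alpha_Q'^2\mu(Q)<\infty$. It suffices to bound the left side by $C\Sigma$. Let $(\phi_Q)$ be a partition of unity by cutoffs at scale $\la_k$ supported in $2Q$. Then $u=\sum\phi_Qh_Q$ converges in $L^2$, and $\|f-u\|\lesssim\la\Sigma^{1/2}$.

Let $\|g\|=1$ and $v=\cE_\la^*g$. Then $\langle\la\cH\cE_\la f,g\rangle=\la\langle f,\cH^*v\rangle$, and $\la|\langle f-u,\cH^*v\rangle|\lesssim\Sigma^{1/2}$ by \eqref{res1}. By \eqref{comm},
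\[
\langle u,\cH^*v\rangle=\sum_Q\fa(\phi_Qh_Q,v)=\langle F_0,v\rangle+\langle F_1,\nabla v\rangle,
\]
where
\[
F_0=\sum_Q\big(\phi_Q\cH h_Q+h_Q\partial_t\phi_Q-\langle\A\nabla h_Q,\nabla\phi_Q\rangle\big),\qquad F_1=\sum_Qh_Q\A\nabla\phi_Q.
\]
These series converge in $L^2$ by \eqref{cacc} and bounded overlap.

Fix $P\in\cD_k$. Since $\sum\phi_Q=1$, on $P$ we may replace $h_Q$ by $h_Q-h_P$ in every term containing a derivative of $\phi_Q$. If $2Q$ meets $P$, then \eqref{cacc} in $4P\cap4Q$ gives
\[
\la^{-1}\|h_Q-h_P\|_{L^2(P\cap2Q)}+\|\nabla(h_Q-h_P)\|_{L^2(P\cap2Q)}\lesssim(\alpha'_P+\alpha'_Q)\mu(P)^{1/2}.
\]
Thus $\la\|F_0\|+\|F_1\|\lesssim\Sigma^{1/2}$, and \eqref{res1} completes the proof.
\end{proof}

We claim that Theorem~\ref{main} follows from the estimate
\begin{equation}\label{goal}
\sum_Q\alpha_Q(f)^2\mu(Q)\lesssim\|\D f\|^2\qquad(f\in\E).
\end{equation}
Indeed, \eqref{goal} and Lemma~\ref{glue} give $\int_0^\infty\|\la\cH\cE_\la f\|^2\,d\la/\la\lesssim\|\D f\|^2$. From here we argue as in \cite[Sec.~6]{AtEN}. For $f\in\dom(\cH)$ this integral is comparable to $\|\sqrt\cH f\|^2$, by McIntosh's quadratic estimates for maximal accretive operators \cite[Ch.~7]{Haase}. By density, $\E\subset\dom(\sqrt\cH)$ and $\|\sqrt\cH f\|\lesssim\|\D f\|$. Reversing time, we get the same for $\cH^*$. Then \eqref{kaplan} yields, for $f\in\dom(\cH)$,
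\[
\|\D f\|^2\lesssim\|\sqrt\cH f\|\,\|\sqrt{\cH^*}(1+\delta_0H_t)f\|\lesssim\|\sqrt\cH f\|\,\|\D f\|.
\]
Since $\dom(\cH)$ is a core for $\sqrt\cH$, the claim follows.

\section{Principal part approximation}

We use two parameters, $M\ge1$ and $\eps\in(0,1)$. The first is fixed in Lemma~\ref{corona}, independently of the second. Implicit constants do not depend on $\eps$ until it is fixed in Section~\ref{s:proof}.

\begin{defn}
A \emph{frame} of length $j\ge0$ on a tree $S$ is a tuple $y=(y_1,\dots,y_j)\in\E^j$ such that, for all $Q\in S$, all $i\le j$ and all $z\in\operatorname{span}(y_1,\dots,y_{i-1})$,
\[
o_Q(y_i)\le M,\qquad o_Q(y_i-z)\ge\tfrac12,\qquad\sum_{P\in S,\,P\supset Q}\beta_P(y_i)^2\le\eps^2.
\]
For $c\in\C^j$ we write $y^c=\sum c_iy_i$ and $y^c_k=(y^c)_k$.
\end{defn}

A frame on $S$ is also a frame on every tree contained in $S$.

\begin{lem}\label{corona}
There is a structural $M$ with the following property. Let $y$ be a frame of length $j\ge0$ on a tree $S$ with top $R$, and let $f\in\E$. Then $S$ can be partitioned into trees $T$, with tops $R_T$ and vectors $c_T\in\C^j$, such that $r_T=f-y^{c_T}$ and $\rho_T=o_{R_T}(r_T)$ satisfy:
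\begin{enumerate}
\item[(i)] $\rho_T\le o_{R_T}(f)$, and $o_Q(r_T)\le M\rho_T$ for $Q\in T$;
\item[(ii)] either $T=\{R_T\}$, or $\rho_T>0$ and $(y,r_T/\rho_T)$ is a frame on $T$;
\item[(iii)] $\displaystyle\sum_T\rho_T^2\mu(R_T)\lesssim o_R(f)^2\mu(R)+\eps^{-2}\sum_{Q\in S}\max_T\beta_Q(r_T)^2\mu(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\rho(Q)=\min_co_Q(f-y^c)$. The first top is $R$. Given a top $R_T$, let $c_T$ attain the minimum, so that $\rho_T=\rho(R_T)$. We define $T$ and a family $\mathcal N_T$ of new tops.

If $\beta_{R_T}(r_T)\ge\eps\rho_T$, let $T=\{R_T\}$ and let $\mathcal N_T$ consist of the children of $R_T$ in $S$. Otherwise let $\mathcal N_T$ consist of the maximal cubes $P\in S$, $P\subsetneq R_T$, that satisfy at least one of
\[
\text{(a) }\rho(P)<\tfrac12\rho_T,\qquad\text{(b) }o_P(r_T)>M\rho_T,\qquad\text{(c) }\sum_{P\subset Q\subset R_T}\beta_Q(r_T)^2>\eps^2\rho_T^2.
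\]
In this case $T$ consists of the cubes of $S$ inside $R_T$ that lie in no member of $\mathcal N_T$. Properties (i) and (ii) hold by construction.

Let $\Sigma_T=\sum_{Q\in T\cup\mathcal N_T}\beta_Q(r_T)^2\mu(Q)$. We claim that, for $M$ large,
\begin{equation}\label{contract}
\sum_{P\in\mathcal N_T}\rho(P)^2\mu(P)\le\tfrac12\rho_T^2\mu(R_T)+CM^2\eps^{-2}\Sigma_T.
\end{equation}
Every $P\in\mathcal N_T$ has its parent in $T$, so $\rho(P)\le o_P(r_T)\le C_0M\rho_T$. This gives \eqref{contract} in the first case. In the second case we treat the three types separately.

Cubes of type (a) contribute at most $\frac14\rho_T^2\mu(R_T)$. Cubes of type (c) have total measure at most $(\eps\rho_T)^{-2}\Sigma_T$, so they contribute at most $C_0^2M^2\eps^{-2}\Sigma_T$. The parent $Q\in T$ of a cube of type (b) satisfies $o_Q(r_T)>M\rho_T/C_0$. By \eqref{weak2} on $T$, these cubes contribute at most
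\[
CM^2\rho_T^2\big(M^{-p}\mu(R_T)+(M\rho_T)^{-2}\Sigma_T\big).
\]
Since $p>2$, we can fix $M$ with $CM^{2-p}\le\frac14$. This proves \eqref{contract}.

Now sum \eqref{contract} over $T$. Each top other than $R$ occurs once on the left, and each cube occurs in at most two of the sums $\Sigma_T$. All sums are finite, so (iii) follows by absorption.
\end{proof}

\begin{lem}\label{length}
There are structural $j_0$ and $\eps_0$ such that, for $\eps\le\eps_0$, every frame on a tree with more than one cube has length at most $j_0$.
\end{lem}

\begin{proof}
Let $R\in\cD_m$ be the top and let $P\in S$ be a child of $R$. Put $u_i=(y_i)_m$. By \eqref{UI},
\[
[\nabla u_i]_{2R}+\la_m[\partial_tu_i]_{2R}\lesssim1,\qquad[y_i-u_i]_{4P}\lesssim\eps\la_m.
\]
For $k\ge m+2$, let $\bar u_i$ be the function on $4P$ that equals the mean of $u_i$ over $2Q$ on each $Q\in\cD_k$ meeting $4P$. By \eqref{poinc}, $[u_i-\bar u_i]_{4P}\lesssim\la_k$. Fix $k-m$ and $\eps_0$ structural so that $[y_i-\bar u_i]_{4P}\le\la_{m+1}/8$.

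Modulo constants, the $\bar u_i$ lie in a space of structurally bounded dimension. In the norm $o_P$ they have size at most $M+1$ and mutual distances at least $1/4$. Hence their number is structurally bounded.
\end{proof}

From now on $\eps\le\eps_0$ and all frames have length at most $j_0+1$. The first two frame conditions bound $c_j,c_{j-1},\dots,c_1$ in turn by a multiple of $o_Q(y^c)$. The third can be integrated over a cube. Thus, for $Q\in S$,
\begin{equation}\label{frame}
o_Q(y^c)\sim|c|,\qquad\sum_{P\in S,\,P\subset Q}\beta_P(y^c)^2\mu(P)\lesssim\eps^2|c|^2\mu(Q).
\end{equation}
In particular, $\beta_Q(y^c)\lesssim\eps|c|$.

\section{Proof of Theorem \ref{main}}\label{s:proof}

For a frame $y$ on $S$ and $Q\in S$, put $\gamma_Q=\max_{|c|=1}\alpha_Q(y^c)$. By \eqref{frame}, $\gamma_Q\lesssim1$. This quantity is our principal part, and it satisfies a Carleson estimate.

\begin{prop}\label{carleson}
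There are structural constants $\eps$ and $K_j\ge1$, $1\le j\le j_0+1$, such that every frame of length $j$ on a tree $S$ with top $R$ satisfies
\[
\sum_{Q\in S}\gamma_Q^2\mu(Q)\le K_j\mu(R).
\]
\end{prop}

Suppose that the proposition is known for length $j+1$, and apply Lemma~\ref{corona} with a frame of length $j$. By (ii), and since $\alpha_Q\le o_Q$ when $T$ is a single cube,
\begin{equation}\label{rem}
\sum_{Q\in T}\alpha_Q(r_T)^2\mu(Q)\le K_{j+1}\rho_T^2\mu(R_T).
\end{equation}

Let us first deduce \eqref{goal}. Take the empty frame, so that $r_T=f$. Then \eqref{rem} and (iii) give, for every tree $S$ with top $R$,
\[
\sum_{Q\in S}\alpha_Q(f)^2\mu(Q)\lesssim o_R(f)^2\mu(R)+\sum_{Q\in S}\beta_Q(f)^2\mu(Q).
\]
Let $S$ exhaust the subcubes of $R$, sum over $R\in\cD_m$, use \eqref{LP}, and let $m\to-\infty$. This proves \eqref{goal}, and hence Theorem~\ref{main}.

\begin{proof}[Proof of Proposition~\ref{carleson}]
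We use downward induction on $j$. For $j=j_0+1$, Lemma~\ref{length} gives $S=\{R\}$, and the claim is trivial. Let $1\le j\le j_0$ and assume the claim for $j+1$. The smallness conditions imposed on $\eps$ below are structural and do not involve $K_{j+1}$.

\subsection*{Step 1: A substitute for the averaged gradient}
For $Q\in S\cap\cD_k$, $u\in\E$ and $c,\xi\in\C^j$, put
\[
\Gamma_Q(u,\xi)=\fint_Q\langle\nabla u,\nabla y_k^\xi\rangle\,d\mu,\qquad W_Q(c,\xi)=\Gamma_Q(y^c_k,\xi).
\]
By \eqref{UI} and \eqref{frame}, $[\nabla y_k^c]_{2Q}\lesssim|c|$, so $|W_Q(c,\xi)|\lesssim|c||\xi|$. With $\theta=\eta(\frac12-\frac1p)$, we claim that
\begin{equation}\label{weakcont}
|\Gamma_Q(u,\xi)|\lesssim(s^\theta+\eps)[\nabla u]_Q+s^{-1}o_Q(u)\qquad(|\xi|=1,\ 0<s<1).
\end{equation}
Let $g=y_k^\xi$ and $\psi=\min\{1,\dist(\cdot,Z\setminus Q)/(s\la_k)\}$. By \eqref{thin} and \eqref{UI}, the part of $\Gamma_Q$ carrying the factor $1-\psi$ is bounded by the first term in \eqref{weakcont}. For the other part and any constant $c_0$,
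\[
\int\psi\langle\nabla u,\nabla g\rangle\,d\mu=\int(u-c_0)\big(\psi\,\overline{Lg}-\langle\nabla\psi,\nabla g\rangle\big)\,d\mu .
\]
Since $\la_k[Lg]_{4Q}\lesssim\eps$ and $|\nabla\psi|\le(s\la_k)^{-1}1_{2Q}$, this proves \eqref{weakcont}.

\subsection*{Step 2: Decomposition into sectors}
Call $Q\in S$ \emph{inner} if all its children are in $S$. Every other cube of $S$ has a child outside $S$, and these children are pairwise disjoint. Hence the cubes that are not inner contribute at most $C\mu(R)$ to the sum.

Let $Q\in\cD_k$ be inner and take a child $P$ with $4\sigma P\subset Q$. By \eqref{frame} and \eqref{poinc},
\[
|c|\lesssim o_P(y^c)\lesssim[\nabla y^c_k]_{4\sigma P}+\beta_Q(y^c)\lesssim W_Q(c,c)^{1/2}+\eps|c|.
\]
For small $\eps$ there is thus a structural $c_*>0$ with
\begin{equation}\label{nondeg}
W_Q(c,c)\ge3c_*|c|^2.
\end{equation}

By Hahn--Banach there is a linear functional on $\C^j$ of norm $\gamma_Q$ that is dominated by $c\mapsto\alpha_Q(y^c)$. By \eqref{nondeg} it has the form $W_Q(\cdot,\xi')$, and $|\xi'|\gtrsim\gamma_Q$. So there is a unit vector $\xi_Q$ with
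\begin{equation}\label{HB}
\gamma_Q|W_Q(c,\xi_Q)|\lesssim\alpha_Q(y^c)\qquad(c\in\C^j).
\end{equation}
Choose a finite $\eps$-net of the unit sphere of $\C^j$. For $\xi$ in the net, let $S_\xi$ be the set of inner cubes with $|\xi_Q-\xi|\le\eps$. It suffices to bound the sum over one family $S_\xi$.

\subsection*{Step 3: The test function}
Fix $R'\in S_\xi\cap\cD_m$ and put $g=y^\xi_m$. Let $\chi$ be a cutoff at scale $\la_m$ that equals $1$ on $\frac32R'$ and is supported in $2R'$, and put $\tilde g=\chi(g-g_{4R'})$. Then
\[
\la_m^{-1}\|\tilde g\|+\|\nabla\tilde g\|+\la_m\|\partial_t\tilde g\|\lesssim\mu(R')^{1/2},
\]
and so $\|\D\tilde g\|^2\lesssim\mu(R')$. For $0<s<1$ let $h=\cE_{s^2\la_m}\tilde g$. By \eqref{res2},
\begin{equation}\label{test}
\|\D h\|+(s^2\la_m)^{-1}\|h-\tilde g\|+s^2\la_m\|\cH h\|\lesssim\mu(R')^{1/2}.
\end{equation}
Now \eqref{weakcont} gives $|\Gamma_{R'}(h-\tilde g,\xi)|\lesssim s^\theta+\eps+s$, while $\Gamma_{R'}(\tilde g,\xi)\ge3c_*$ by \eqref{nondeg}. We fix $s$ structural so that, for all small $\eps$,
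\begin{equation}\label{accr}
\fint_{R'}\Phi\,d\mu\ge2c_*,\qquad\text{where }\Phi=\Re\langle\nabla h,\nabla g\rangle.
\end{equation}
Since $h$ is a competitor in the definition of $\alpha_Q(h)$,
\begin{equation}\label{hgood}
\sum_{Q\subset R'}\alpha_Q(h)^2\mu(Q)\lesssim\sum_{k\ge m}\la_k^2\|\cH h\|^2\lesssim\mu(R').
\end{equation}

\subsection*{Step 4: Stopping times}
Call a cube $Q\in S\cap\cD_k$, $Q\subset R'$, \emph{bad} if it satisfies at least one of
\[
\fint_Q\Phi\,d\mu<c_*,\qquad o_Q(h)+[\nabla h]_Q>N,\qquad[\nabla(y^\xi_k-g)]_Q>\sqrt\eps,
\]
where $N\ge1$ is to be chosen. Let $\Omega_1,\Omega_2,\Omega_3$ be the unions of the cubes of the three kinds. By \eqref{accr}, \eqref{test} and \eqref{UI},
\[
c_*\le\frac1{\mu(R')}\int_{R'\setminus\Omega_1}\Phi\,d\mu\lesssim\Big(\frac{\mu(R'\setminus\Omega_1)}{\mu(R')}\Big)^{\frac12-\frac1p}+\eps.
\]
For small $\eps$ this gives $\mu(\Omega_1)\le(1-3\vartheta)\mu(R')$ with a structural $\vartheta>0$.

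By \eqref{weak2}, \eqref{LP}, \eqref{test} and the maximal theorem, $\mu(\Omega_2)\lesssim N^{-2}\mu(R')$. By \eqref{weak1} and \eqref{frame}, $\mu(\Omega_3)\lesssim\eps\mu(R')$. We fix $N$ structural and take $\eps$ small, so that
\begin{equation}\label{small}
\mu(\Omega_1\cup\Omega_2\cup\Omega_3)\le(1-\vartheta)\mu(R').
\end{equation}
The cubes of $S$ inside $R'$ that lie in no bad cube form a tree $S'$ with top $R'$, and
\begin{equation}\label{onS}
\Re\Gamma_Q(h,\xi)\ge c_*-N\sqrt\eps\qquad(Q\in S').
\end{equation}

\subsection*{Step 5: Choice of $\eps$ and the induction hypothesis}
Apply Lemma~\ref{corona} to the frame $y$ on $S'$ and the function $h$. By (i), $o_{R_T}(y^{c_T})\le2N$, so $|c_T|\lesssim1$. Hence $\max_T\beta_Q(r_T)\lesssim\beta_Q(h)+\sum_i\beta_Q(y_i)$. Now (iii), \eqref{LP} and \eqref{frame} give
\begin{equation}\label{pack}
\sum_T\rho_T^2\mu(R_T)\lesssim\eps^{-2}\mu(R').
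\end{equation}

Suppose first that $\rho_T\le\eps$, and let $Q\in T\cap S_\xi\cap\cD_k$. The function
\[
u=h-y_k^{c_T}=r_T+(y^{c_T}-y_k^{c_T})
\]
satisfies $o_Q(u)\le M\rho_T+\beta_Q(y^{c_T})\lesssim\eps$ and $[\nabla u]_Q\lesssim1$. Apply \eqref{weakcont} with parameter $\sqrt\eps$. Together with \eqref{onS} and $|\xi_Q-\xi|\le\eps$, this yields
\[
\Re W_Q(c_T,\xi_Q)\ge c_*-C\eps^{\theta/2}.
\]
We now fix $\eps$ so that the right side is at least $c_*/2$ and all earlier conditions hold. From here on, constants may depend on $\eps$. By \eqref{HB},
\[
\gamma_Q\lesssim\alpha_Q(y^{c_T})\le\alpha_Q(h)+\alpha_Q(r_T).
\]

Suppose next that $\rho_T>\eps$. Either $T$ is a single cube, or $y$ extends to a frame of length $j+1$ on $T$. In both cases
\[
\sum_{Q\in T}\gamma_Q^2\mu(Q)\lesssim K_{j+1}\mu(R_T)\lesssim K_{j+1}\rho_T^2\mu(R_T).
\]
Summing over all $T$ and using \eqref{hgood}, \eqref{rem} and \eqref{pack}, we arrive at
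\begin{equation}\label{saw}
\sum_{Q\in S'\cap S_\xi}\gamma_Q^2\mu(Q)\lesssim K_{j+1}\mu(R').
\end{equation}

\subsection*{Step 6: Absorption}
Since $S$ is finite, so is
\[
\mathcal C=\max_{R'\in S_\xi}\frac1{\mu(R')}\sum_{Q\in S_\xi,\,Q\subset R'}\gamma_Q^2\mu(Q).
\]
The cubes of $S_\xi\setminus S'$ inside $R'$ lie in $\Omega_1\cup\Omega_2\cup\Omega_3$. Group them under the maximal ones. Then \eqref{small} and \eqref{saw} give $\mathcal C\le CK_{j+1}+(1-\vartheta)\mathcal C$, so $\mathcal C\lesssim K_{j+1}$. Summing over the maximal cubes of $S_\xi$ and over the net completes the induction.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{s:counter}

For a maximal accretive operator $T$, let $k(T)\in[0,\infty]$ be the best constant in
\[
\|T^{1/2}u\|^2\le k(T)\Re\langle Tu,u\rangle\qquad(u\in\dom(T)).
\]
Clearly $k(sT)=k(T)$ for $s>0$, $k((1+T)^{-1})=k(1+T)$, and $k(T\oplus T')=\max\{k(T),k(T')\}$.

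\begin{lem}\label{lsc}
Let $T_\nu$ be uniformly bounded accretive operators on a Hilbert space, and let $T$ be a bounded accretive operator on a closed subspace. If $T_\nu u\to Tu$ for all $u$ in the subspace, then $k(T)\le\liminf k(T_\nu)$.
\end{lem}

\begin{proof}
For $s>0$ and $u$ in the subspace,
\[
(s+T_\nu)^{-1}u-(s+T)^{-1}u=(s+T_\nu)^{-1}(T-T_\nu)(s+T)^{-1}u\to0.
\]
Hence $T_\nu^{1/2}u\to T^{1/2}u$ by \eqref{bala} and dominated convergence.
\end{proof}

\subsection{A finite graph}
A \emph{graph operator} acts on $\C^\nu$, with inner product $\sum m_iu_i\bar v_i$, and is associated with a form
\[
\sum_{i<j}a_{ij}c_{ij}(u_i-u_j)\overline{(v_i-v_j)},\qquad m_i>0,\quad c_{ij}\ge0,\quad|a_{ij}-1|\le\kappa.
\]

\begin{lem}\label{graph}
For every $K$ there is a graph operator $T$ with $k(T)>K$.
\end{lem}

\begin{proof}
We may assume $K>3$. Let $J$ be the real symmetric $N\times N$ Toeplitz matrix with symbol $\operatorname{sgn}\cos$. Thus $\|J\|\le1$, the diagonal vanishes, and
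\[
J_{jl}=\frac{2\sin(\pi(j-l)/2)}{\pi(j-l)}\qquad(j\ne l).
\]
Let $J_-$ be its lower triangular part. Testing on the vector with entries $e^{i\pi j/2}$ shows that
\[
\|J_-\|\ge\frac2{\pi N}\sum_{m<N,\ m\text{ odd}}\frac{N-m}m\ge c\log N.
\]
Put $D=\operatorname{diag}(\varrho^j)$ and $T_z=D(1+zJ)D$ for $|z|<1$. The derivative $Y$ of $T_z^{1/2}$ at $z=0$ solves $YD+DY=DJD$. Hence
\[
(YD^{-1})_{jl}=J_{jl}\frac{\varrho^j}{\varrho^j+\varrho^l},
\]
and $YD^{-1}\to J_-$ as $\varrho\to\infty$. For large $\varrho$, Cauchy's estimate gives $z$ with $|z|=\kappa$ and $\|T_z^{1/2}D^{-1}\|\ge\frac12c\kappa\log N$. Since $\Re\langle T_zu,u\rangle\le2|Du|^2$, we have $k(T_z)>K$ for large $N$. Diagonalizing $J$, we can write
\[
T_z=\sum_la_lv_lv_l^\top,\qquad v_l\in\R^N\setminus\{0\},\quad|a_l-1|\le\kappa.
\]

Give $\R^N$ the standard Gaussian measure. Let $\cF_l$ be the $\sigma$-algebra generated by the projection onto $v_l^\perp$, and let $\mathbb E_l$ be the corresponding conditional expectation. The linear functions form an isometric copy of $\C^N$ in $L^2$. On it, the operator $\sum_la_l|v_l|^2(1-\mathbb E_l)$ acts as $T_z$.

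Approximate each $\cF_l$ by an increasing sequence of finite $\sigma$-algebras. By martingale convergence and Lemma~\ref{lsc}, there are finite $\cF_l'$ such that $T'=\sum_la_l|v_l|^2(1-\mathbb E'_l)$ has $k(T')>K$. Let $\cF'$ be generated by all the $\cF'_l$. On $L^2(\cF')^\perp$, $T'$ is the scalar $\sum a_l|v_l|^2$, for which $k\le3$. So the restriction $T$ of $T'$ to $L^2(\cF')$ has $k(T)>K$.

Finally, let $m_i$ be the measures of the non-null atoms of $\cF'$. Then
\[
\langle(1-\mathbb E_l')u,v\rangle=\sum_C\sum_{i<j\text{ in }C}\frac{m_im_j}{m(C)}(u_i-u_j)\overline{(v_i-v_j)},
\]
where $C$ runs over the non-null atoms of $\cF_l'$ and $m(C)$ is the measure of $C$. Hence $T$ is a graph operator, with each $a_{ij}$ a convex combination of the $a_l$.
\end{proof}

The inequality $k(T)>K$ is unaffected if all $m_i$, or all $c_{ij}$, are multiplied by a positive constant. By Lemma~\ref{lsc} it also survives small perturbations of these numbers. In particular, we may assume that all $c_{ij}>0$.

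\subsection{Rooms and doors}
Fix $K$ and such a graph with $\nu$ vertices. We label the cell $\mathbf k+[0,1]^n$ by $\mathbf k\in\mathbb Z^3\times\{0\}\subset\mathbb Z^n$. The \emph{room} $\Omega_i$ is the interior of the union of the cells
\[
(l,i,0),\ (i,l,1)\quad(1\le l\le\nu)\qquad\text{and}\qquad(i,i,l)\quad(2\le l\le h_i).
\]
The rooms are disjoint and connected. Let $\Gamma=\bigcup\partial\Omega_i$ and $w_0=\min\{1,\dist(\cdot,\Gamma)\}$. Then $w_0(\Omega_i)=c_nh_i+O(1)$ as $h_i\to\infty$, with $c_n>0$. By choosing the heights $h_i$, we may therefore assume that $m_i=w_0(\Omega_i)$.

For $i<j$, the cell $(j,i,0)$ of $\Omega_i$ and the cell $(j,i,1)$ of $\Omega_j$ share a face in $\{x_3=1\}$. The \emph{door} $F_{ij}$ is a relatively open $(n-1)$-cube concentric with this face. After scaling down the $c_{ij}$, we can choose it with area $|F_{ij}|=2c_{ij}$ and side at most $1/4$. Let $r_0=1/8$. The $r_0$-neighbourhoods $U_{ij}$ of the doors are disjoint, and $\dist(x,\Gamma)=|x_3-1|$ on them.

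Let $a=a_{ij}$ on $U_{ij}$ and $a=1$ elsewhere. Let $\Omega$ be the union of the rooms and doors, and put $\Gamma'=\Gamma\setminus\bigcup F_{ij}$. Thus $\Omega$ is open and $\partial\Omega\subset\Gamma'$. For $0<\eps<r_0$, now a new parameter, define
\[
w_\eps=\min\{1,\dist(\cdot,\Gamma)+\eps\dist(\cdot,\Gamma')\},\qquad\ell=\log(r_0/\eps).
\]
Let $L_\eps$ be the operator in $L^2(\Omega,w_\eps)$ associated with $\int_\Omega a\nabla u\cdot\overline{\nabla v}\,w_\eps\,dx$, on the space of all $u\in H^1_{\rm loc}(\Omega)$ with $u,\nabla u\in L^2(w_\eps)$. By Lemma~\ref{lsc} we can fix $s_0>0$ with $k(1+s_0T)>K$.

\begin{lem}\label{limit}
For all small $\eps$ we have $k(1+s_0\ell L_\eps)>K$.
\end{lem}

\begin{proof}
Identify vectors in $\C^\nu$ with functions that are constant on each room. Let $f\in\C^\nu$, $v=(1+s_0T)^{-1}f$ and $u_\eps=(1+s_0\ell L_\eps)^{-1}f$. We show that $\|u_\eps-v\|_{L^2(\Omega,w_\eps)}\to0$. In this proof constants may depend on everything but $\eps$.

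Let $\zeta(r)$ be $\ell^{-1}\log(r_0/r)$ truncated to $[0,1]$, and write $F_{ji}=F_{ij}$. On $\Omega_i$ set
\[
v_\eps=v_i+\tfrac12\sum_{j\ne i}(v_j-v_i)\,\zeta(\dist(\cdot,F_{ij})).
\]
This function is constant near each door, so it lies in the form domain. It converges to $v$ boundedly almost everywhere.

Use coordinates $(x',s)$ with $s=x_3-1$. Let $C_{ij}=F_{ij}\times\{|s|<r_0\}$ and $\Psi=\frac12\sum_{i<j}(v_j-v_i)1_{C_{ij}}e_3$. We claim that
\begin{equation}\label{flux}
\int_\Omega|\ell w_\eps\nabla v_\eps-\Psi|^2\,w_\eps^{-1}\,dx=O(1).
\end{equation}
The integrand vanishes outside the sets $U_{ij}$. Inside $U_{ij}$ there are three regions.
\begin{itemize}
\item In $C_{ij}\cap\{|s|>\eps\}$ we have $\ell\nabla v_\eps=\Psi/|s|$ and $0\le w_\eps-|s|\le\eps$. The integrand is $O(\eps^2|s|^{-3})$.
\item In $C_{ij}\cap\{|s|<\eps\}$ it is $O\big((|s|+\eps\dist(x',\partial F_{ij}))^{-1}\big)$. Integration in $s$ gives $O\big(\log(1+1/\dist(x',\partial F_{ij}))\big)$, which is integrable over $F_{ij}$.
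\item In $U_{ij}\setminus C_{ij}$ we have $w_\eps\le2\dist(x,\partial F_{ij})$, and the integrand is $O(1/\dist(x,\partial F_{ij}))$. This is integrable because $\partial F_{ij}$ has codimension two.
\end{itemize}
This proves \eqref{flux}. Since $\int|\Psi|^2w_\eps^{-1}=O(\ell)$, we also get $\ell\int|\nabla v_\eps|^2w_\eps=O(1)$.

Consequently $z_\eps=u_\eps-v_\eps$ satisfies $\int_\Omega(|z_\eps|^2+\ell|\nabla z_\eps|^2)w_\eps=O(1)$. As $w_\eps\ge w_0$, every sequence $\eps\to0$ has a subsequence along which $z_\eps$ converges in $H^1_{\rm loc}(\Omega_i)$ to a constant $z_i$, for each $i$. By \eqref{flux},
\begin{align*}
\ell\int_\Omega a\nabla v_\eps\cdot\overline{\nabla z_\eps}\,w_\eps&=\int_\Omega a\Psi\cdot\overline{\nabla z_\eps}+O(\ell^{-1/2})\\
&\to\sum_{i<j}a_{ij}c_{ij}(v_j-v_i)\overline{(z_j-z_i)}=\langle Tv,z\rangle.
\end{align*}
Here we integrated $\partial_sz_\eps$ over $C_{ij}$ and used that the two ends of this cylinder are compactly contained in the rooms. Moreover, $w_\eps^{1/2}z_\eps\to w_0^{1/2}z$ weakly in $L^2(\Omega)$. Testing the equation for $u_\eps$ with $z_\eps$, we conclude that
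\begin{align*}
\int_\Omega|z_\eps|^2w_\eps&\le\Re\int_\Omega\big((f-v_\eps)\bar z_\eps-s_0\ell\,a\nabla v_\eps\cdot\overline{\nabla z_\eps}\big)w_\eps\\
&\to\Re\langle f-v-s_0Tv,z\rangle=0.
\end{align*}

It follows that the accretive contractions $w_\eps^{1/2}(1+s_0\ell L_\eps)^{-1}w_\eps^{-1/2}$ on $L^2(\Omega,dx)$ converge to $w_0^{1/2}(1+s_0T)^{-1}w_0^{-1/2}$ on the subspace $w_0^{1/2}\C^\nu$. Lemma~\ref{lsc} completes the proof.
\end{proof}

\subsection{Conclusion}
For each positive integer $K$, perform this construction and dilate it, replacing $w_\eps,a$ by $w_\eps(\tau\,\cdot),a(\tau\,\cdot)$ with $\tau^2=s_0\ell$. The resulting operator is unitarily equivalent to $s_0\ell L_\eps$. Take $\eps$ so small that Lemma~\ref{limit} applies, $\tau\ge1$, and both dilated functions equal $1$ outside the unit ball. Translate this ball to have centre $10Ke_1$. These pieces define $w$ and $a$ on $\R^n$, with $w=a=1$ outside the balls.

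\subsection*{The Muckenhoupt condition}
Let $p>2$ and let $\Pi$ be the union of all hyperplanes $\{x_l\in\mathbb Z\}$. Each $w_\eps$ is $2$-Lipschitz and satisfies $\dist(\cdot,\Pi)\le w_\eps\le1$. Since $1/(p-1)<1$, every cube $Q$ of side $r$ satisfies
\[
\Big(\fint_Qw_\eps^{-1/(p-1)}dx\Big)^{p-1}\le\frac{C_{n,p}}{\min\{r,1\}}.
\]
If $\sup_Qw_\eps\le4\sqrt n\,r$, this gives the $A_p$-condition on $Q$. Otherwise $\sup_Qw_\eps\le2\inf_Qw_\eps$, and the condition is trivial. So $[w_\eps]_{A_p}$ is bounded in terms of $n$ and $p$ alone.

A cube of side at most $1$ meets at most one of the balls, so $w$ satisfies the $A_p$-condition on such cubes. On larger cubes we use that $w\le1$ and that $w^{-1/(p-1)}$ has uniformly bounded averages over unit cubes. Hence $w\in A_p$.

\subsection*{Failure of the estimate}
The weight $w$ is continuous and positive outside a closed null set $N_w$, which is a locally finite union of pieces of hyperplanes. So the gradient is closable, and $\cH$ is maximal accretive by Section~\ref{s:op}.

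Locally, $w\le C\dist(\cdot,N_w)$. Let $\theta_r$ be $\log(\dist(\cdot,N_w)/r^2)/\log(1/r)$ truncated to $[0,1]$. Then $\int|\nabla\theta_r|^2w=O(1/\log(1/r))$ on bounded sets. Truncation, multiplication by $\theta_r$ and mollification show that
\[
V=\{u\in H^1_{\rm loc}(\R^n\setminus N_w):u,\nabla u\in L^2(w)\}.
\]
The boundary of each copy of $\Omega$ lies in $N_w$. Therefore each of the operators $s_0\ell L_\eps$ is, up to unitary equivalence, an orthogonal direct summand of $L_\A=-w^{-1}\operatorname{div}(aw\nabla)$. By Lemma~\ref{limit}, $k(1+L_\A)=\infty$.

Suppose that $\E\subset\dom(\sqrt\cH)$. The closed graph theorem and \eqref{auto} give $\|\sqrt{L_\A}f\|_{L^2(w)}\le C\|f\|_V$ for $f\in\dom(L_\A)$. By \eqref{bala}, $(1+L_\A)^{1/2}-L_\A^{1/2}$ is bounded. Since $\|f\|_V^2\le2\Re\langle(1+L_\A)f,f\rangle$, we obtain $k(1+L_\A)<\infty$. This contradiction proves Theorem~\ref{counter}.\qed

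\end{document}
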